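\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qab}{\Q^{\rm ab}}
\newcommand{\VV}{\mathbb V}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bN}{\mathbf N}
\newcommand{\bR}{\mathbf R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\tG}{\widetilde{\mathbf G}}
\newcommand{\tN}{\widetilde{\mathbf N}}
\newcommand{\tV}{\widetilde V}
\newcommand{\tpi}{\widetilde\pi}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\sn}{\mathsf n}
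\newcommand{\sm}{\mathsf m}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rO}{\operatorname{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Rationality of modular forms on ${\rm O}(2p,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG=\rO(V)$, where $V$ is a rational quadratic space of signature $(2p,q)$ and Witt index at least $p$. We study the cusp forms on $\bG$ whose archimedean component is the Borel--de Siebenthal discrete series of scalar weight $\ell$. They are holomorphic for $p=1$ and quaternionic for $p=2$. In general they are attached to the period domain of Hodge structures of weight two. For $\ell\geq 10\dim V$ we prove that they have a Fourier expansion with scalar coefficients, and that the whole space, at every level, is spanned by forms whose coefficients are cyclotomic numbers. This gives an arithmetic theory of Fourier coefficients on non-Hermitian groups of arbitrarily large real rank.
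\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Holomorphic modular forms on a tube domain are sections of algebraic vector bundles, and they are spanned by forms with algebraic Fourier coefficients. One would like to know which non-holomorphic automorphic forms share this property.

The quaternionic discrete series of Gross and Wallach \cite{GW} have been the main test case. Their Fourier expansions are described in \cite{Po1} and, for ${\rm U}(2,n)$, in \cite{HMY}. On ${\rm U}(2,n)$, algebraicity is proved in \cite{HMY} for certain theta lifts, and Kim and Shan \cite{KS} prove rationality for a family of Eisenstein series. For full spaces of cusp forms, Pollack treats $G_2$ in even weight at least $6$ \cite{Po3}, and $F_4,E_6,E_7,E_8$ \cite{Po4}. The latter paper leaves open the orthogonal groups ${\rm SO}(4,q)$. All these groups have real rank at most $4$.

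The same question arises in Hodge theory, where one seeks an arithmetic structure on the automorphic cohomology of a non-classical period domain by means of expansions at the boundary. See Carayol \cite{C} for ${\rm U}(2,1)$, and \cite{KP} for the general framework.

In this paper we go beyond the quaternionic case and treat the period domains $\rO(2p,q)/({\rm U}(p)\times\rO(q))$, which classify Hodge structures of weight two with Hodge numbers $(p,q,p)$, for all $q\geq p\geq1$.

To state the result, let $V$ be a quadratic space over $\Q$ of signature $(2p,q)$ containing a totally isotropic subspace $X$ of dimension $p$, and let $\bG=\rO(V)$. Let $\bN$ be the unipotent radical of the stabilizer of $X$, and $\bZ=[\bN,\bN]$. The characters of $\bN(\Q)\backslash\bN(\A)$ are indexed by $T\in V_0^p$, where $V_0\simeq X^\perp/X$. We write $T>0$ if the Gram matrix of $T$ is positive definite.

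Let $\VV_\ell$ be the representation of $\rO(2p)$ of highest weight $(\ell,\dots,\ell)$. Let $S_\ell(V)$ be the space of $\VV_\ell$-valued cusp forms on $\bG$, of all levels, which generate the discrete series with minimal $K$-type $\VV_\ell\boxtimes\mathbf 1$. For $T>0$ we define in \eqref{eq:W} an explicit function $W_T:\bG(\R)\to\VV_\ell$. Finally, $\Qab\subset\C$ is the field generated by the roots of unity.

\begin{thm}\label{main}
Assume that $\ell\geq10\dim V$.
\begin{enumerate}
\item The constant term along $\bZ$ of any $\varphi\in S_\ell(V)$ has an expansion
\[\varphi_\bZ(g_fg_\infty)=\sum_{T\in V_0^p,\ T>0}a_T(\varphi,g_f)\,W_T(g_\infty),\qquad a_T(\varphi,g_f)\in\C .\]
\item $S_\ell(V)$ is spanned over $\C$ by the set $S_\ell(V;\Qab)$ of those $\varphi$ with $a_T(\varphi,g_f)\in\Qab$ for all $T$ and all $g_f\in\bG(\A_f)$.
\item Suppose that $V$ has Witt index at least $2p-1$, which is automatic if $q>2p$. Then $\varphi$ is determined by its Fourier coefficients, and
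\[S_\ell(V;\Qab)\otimes_{\Qab}\C=S_\ell(V).\]
\end{enumerate}
\end{thm}

Since $S_\ell(V;\Qab)$ is stable under $\bG(\A_f)$, the same statements hold at each level, and we obtain:

\begin{cor}
Let $\ell\geq10\dim V$. For $\varphi\in S_\ell(V)$ and $\tau\in{\rm Aut}(\C/\Qab)$, the numbers $\tau(a_T(\varphi,g_f))$ are the Fourier coefficients of a form in $S_\ell(V)$ of the same level. Under the hypothesis of (3), every Hecke eigenspace has a basis with algebraic Fourier coefficients.
\end{cor}

\begin{rmk}
Some comments on the scope of the theorem are in order.
\begin{enumerate}
\item For $p=2$, the two halves of $\VV_\ell$ are the representations ${\rm Sym}^{2\ell}$ of the two factors of ${\rm Spin}(4)$, and we are dealing with quaternionic modular forms of types $B$ and $D$. For $p\geq3$ the symmetric space is neither Hermitian nor, unless $q=4$, quaternionic, and we know of no earlier result of this kind.
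\item We make no assumption on temperedness or on the non-vanishing of $L$-values.
\item The bound on $\ell$ makes several discrete series integrable. We do not treat the finitely many smaller weights. Unlike \cite{KS}, we do not bound denominators.
\end{enumerate}
\end{rmk}

The algebraic structure is imported from the \emph{higher} coherent cohomology of a Siegel modular variety. Put $n=\dim V$, and enlarge $V$ to $\tV=V\oplus V'$ with $V'$ negative definite of dimension about $4n$. The proof has two parts.
\begin{itemize}
\item Certain non-holomorphic cusp forms $F$ on $\Sp_{2n}$ lift to $S_\ell(\tV)$. Restricting $F$ to $\Sp_{2p}\times\Sp_{2n-2p}$ and pairing with a holomorphic theta series on the second factor is an operation in coherent cohomology. It produces a holomorphic Siegel form of degree $p$. We show that each Fourier coefficient of the lift of $F$ is a finite $\Qab$-linear combination of coefficients of such Siegel forms, up to a single archimedean constant.
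\item The restrictions of these lifts to $\rO(V)$ span $S_\ell(V)$.
\end{itemize}

Several ideas have antecedents. Spanning by theta lifts with algebraic coefficients is the strategy of \cite{Po3}. The kernel \eqref{eq:B} generalizes those used for $p=1$ by Oda \cite{O} and for $p=2$ by Pollack \cite{Po2}. The use of coherent cohomology to study the rationality of theta lifts goes back to Harris and Kudla \cite{HK}. The archimedean correspondences that we need are cases of Li's \cite{Li}. Our non-vanishing arguments are variants of the method of Poincar\'e series; compare \cite{TW,HL}.

Section~\ref{s2} fixes notation and lists the results that we quote. Section~\ref{s3} sets up the Fourier expansion. Section~\ref{s4} introduces the theta lifts and the rational structure on their source. The central computation is in Section~\ref{s5}. Section~\ref{s6} proves the spanning statement and Theorem~\ref{main}.

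\section{Preliminaries on the orthogonal groups of signature $(2p,q)$}\label{s2}

Let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$. We write $[\mathbf J]=\mathbf J(\Q)\backslash\mathbf J(\A)$, and give this quotient volume $1$ when $\mathbf J$ is unipotent. Haar measures on finite adelic groups give rational volume to compact open subgroups. Inner products are linear in the first variable.

\subsection{Quadratic spaces}
Write $V=X\oplus V_0\oplus X^*$, with dual bases $e_1,\dots,e_p$ of $X$ and $f_1,\dots,f_p$ of $X^*$. Tuples of vectors are rows, so matrices act on them from the right, and $(y,y)$ denotes the Gram matrix of a tuple $y$. Fix an orthogonal decomposition $V(\R)=V_+\oplus V_-$ into definite subspaces. Write $y=y_++y_-$ and $K=\rO(V_+)\times\rO(V_-)$, and put $M(y)=(y_+,y_+)-(y_-,y_-)$.

For $a,b\in V$, let $a\wedge b\in\mathfrak o(V)$ be the map $x\mapsto(b,x)a-(a,x)b$. The stabilizer of $X$ has Levi factor $\GL(X)\times\rO(V_0)$. Its unipotent radical is $\bN=\exp(X\wedge V_0+X\wedge X)$, and $\bZ=\exp(X\wedge X)$. To $T\in V_0^p$ we attach the character of $\bN/\bZ$
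\[\psi_T\Big(\exp\sum_i e_i\wedge y_i\Big)=\psi\Big(\sum_i(T_i,y_i)\Big).\]

Put $n=2p+q$. Let $V'$ be $\Q^r$ with the form $-\sum x_i^2$, where $r\in\{4n,4n+1\}$ is chosen so that $D=n+r$ is even. Let $\tV=V\oplus V'$, of signature $(2p,\tilde q)$, with $\tV_+=V_+$. A tilde marks the objects attached to $\tV$ and the same subspace $X$. We set
\[m=n-p,\qquad\kappa=\tilde q/2-p=D/2-2p,\qquad k=\ell-\kappa,\]
and assume throughout that $\ell\geq10n$, so that $\ell\geq 2D-2$.

By Meyer's theorem $\tV$ has Witt index $2p$. Hence $\tV_0$ is the orthogonal sum of hyperbolic planes $\langle e_i,f_i\rangle$, for $p<i\leq2p$, and a negative definite space $U$ of dimension $2\kappa$.

\subsection{Discrete series}
We use the following standard facts about discrete series $\tau$ of connected linear semisimple groups.
\begin{enumerate}
\item[(D1)] \cite{HS} If the Harish-Chandra parameter $\lambda$ satisfies $|(\lambda,\beta)|>\frac12\sum_{\alpha>0}|(\alpha,\beta)|$ for all non-compact roots $\beta$, then the $K$-finite matrix coefficients of $\tau$ are integrable.
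\item[(D2)] Let $\mu$ be the minimal $K$-type of $\tau$. An irreducible unitary representation containing $\mu$ is isomorphic to $\tau$ if it has the infinitesimal character of $\tau$ \cite[Proposition 6.1]{VZ}. The same holds if it contains no $K$-type obtained from $\mu$ by subtracting a non-empty sum of positive non-compact roots \cite[Theorem 1.3]{Sc}.
\item[(D3)] \cite{Wa} A square-integrable automorphic form which generates a discrete series is cuspidal.
\end{enumerate}
Suppose that $\tau$ is integrable with formal degree $d_\tau$, and let $u$ be a $K$-finite unit vector. On any unitary representation, the operator $d_\tau\int\overline{\ip{\tau(g)u}{u}}\,g\,dg$ is the orthogonal projection onto the closed span of the images of $u$ under all embeddings of $\tau$. We call it the \emph{projector of $(\tau,u)$}.

\begin{lemma}\label{L1}
Let $c$ be an integrable $K$-finite matrix coefficient and $J$ a closed unimodular subgroup. For fixed $x$, the integral $\int_J|c(xjg)|\,dj$ is bounded in $g$.
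\end{lemma}
\begin{proof}
Write $c=\beta*c$ with $\beta\in C_c^\infty$. Then $c(xjg)=\int\beta(xjy^{-1})c(yg)\,dy$, and $\int_J|\beta(xjy^{-1})|\,dj$ is bounded in $y$.
\end{proof}

\subsection{Weil representations}
The group $\Sp_{2j}\times\tG$ acts on the Schwartz space $\cS(\tV^j)$, locally and adelically, with
\begin{gather*}
\omega(g)\Phi(x)=\Phi(g^{-1}x),\qquad \omega(\sn(t))\Phi(x)=\psi\big(\tfrac12\tr t(x,x)\big)\Phi(x),\\
\omega(\sm(A))\Phi(x)=\chi(\det A)|\det A|^{D/2}\Phi(xA).
\end{gather*}
Here $\sn(t)$ and $\sm(A)$ are the usual elements of the Siegel parabolic, and $\chi$ is a quadratic character. Over $\A_f$ this action preserves the $\Qab$-valued functions. Put $\theta(h,g;\Phi)=\sum_x\omega(h,g)\Phi(x)$. We write $\omega_U$ and $\theta_U(h;\Psi)$ for the analogous objects attached to $U$. We need two more facts.
\begin{enumerate}
\item[(W1)] \cite{Ho} Howe duality holds over $\R$: the full theta lift of an irreducible representation has finite length and, if non-zero, a unique irreducible quotient. If a discrete series of either group occurs in $L^2(\tV(\R)^j)$, then its isotypic component is irreducible under the product of the two groups. For $j\leq D/2$, infinitesimal characters correspond by $\lambda\leftrightarrow(\lambda,D/2-j-1,\dots,1,0)$ \cite{Pr}.
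\item[(W2)] \cite{We} If $\tilde q>j+1$, then $\int_{[\tG]}\sum_{x\in\tV^j}|\Phi(g^{-1}x)|\,dg$ is finite and is bounded by a continuous seminorm of $\Phi$. This applies to $j=n$ and $j=2n$.
\end{enumerate}
Set $\bH=\Sp_{2n}$. It contains $\bH_1\times\bH_2$, where $\bH_1=\Sp_{2p}$ corresponds to the first $p$ coordinates and $\bH_2=\Sp_{2m}$ to the remaining ones.

For a smooth representation $\mathcal M$ of $\Sp_{2j}(\Q_5)$, let $\mathcal M^{\rm sc}$ be the sum of its irreducible supercuspidal subrepresentations. It is a functorial direct summand. A function on $[\Sp_{2j}]$ which lies in the supercuspidal part is cuspidal.

\begin{lemma}\label{sc}
Let $W\oplus W'$ be a quadratic space of even dimension over $\Q_5$, where $W'$ has Witt index at least $2j$ and $W$ may be zero. For every non-zero linear form $\xi$ on $\cS(W^j)$ there are $\Phi\in\cS((W\oplus W')^j)^{\rm sc}$ and $x'\in W'^j$ with $\xi(\Phi(\cdot+x'))\neq0$.
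\end{lemma}
\begin{proof}
Let $W''$ be the complement of $2j$ hyperbolic planes in $W'$. A partial Fourier transform in the $W'$ variables identifies the Weil representation with $\cS((W\oplus W'')^j)\otimes\cS(M_{2j})$, where $\Sp_{2j}$ acts on the last factor by right translation.

Choose $\Phi'$ in the first factor with $(\xi\otimes1)\Phi'\neq0$. Let $c$ be a supercuspidal matrix coefficient with $c(1)\neq0$, and let $\Phi''$ be the characteristic function of a small neighbourhood of the identity matrix. The vector $\int c(h)\,\omega(h)(\Phi'\otimes\Phi'')\,dh$ lies in the supercuspidal part. Its value at the identity matrix is a non-zero multiple of $\Phi'$, so it is not killed by $\xi\otimes1$.
\end{proof}

Over $\Q_5$, the space $V'$ has Witt index $2n$, because $-1$ is a square. The space $U$ has Witt index at least $2m$ over $\Q_5$, because $2\kappa\geq4m+4$.

\section{Modular forms and their Fourier expansions}\label{s3}

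\subsection{Modular forms on ${\rm O}(2p,q)$}
The representation $\VV_\ell$ is real, and it occurs once in $(\wedge^pV_+\otimes\C)^{\otimes\ell}$. Let $\pi_\ell$ be the discrete series of $\bG(\R)$ with minimal $K$-type $\VV_\ell\boxtimes\mathbf 1$. On the identity component it is the sum of the two discrete series with parameters
\[\big(\ell-\tfrac q2+p-1,\ \dots,\ \ell-\tfrac q2+1,\ \pm(\ell-\tfrac q2);\ \tfrac q2-1,\ \tfrac q2-2,\dots\big).\]
We regard $\VV_\ell$ as a subspace of $\pi_\ell$.

\begin{defi}
$S_\ell(V)$ is the space of functions $\varphi:[\bG]\to\VV_\ell$ for which there is a continuous $\bG(\R)$-map $\iota_\varphi$ from $\pi_\ell^\infty$ to the smooth cusp forms of some level, with $\iota_\varphi(w)=\ip{\varphi(\cdot)}{w}$ for all real $w\in\VV_\ell$.
\end{defi}

Write $\tpi$ for the representation $\pi_\ell$ of $\tG(\R)$. It is integrable by (D1), since $\ell-\tilde q+1>D-3$. Fix a real unit vector $w\in\VV_\ell$, and let $E$ be the projector of $(\tpi,w)$.

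\begin{lemma}\label{res}
The subspace $\VV_\ell\subset\tpi$ generates $\pi_\ell$ under $\bG(\R)$. Restriction of functions maps $S_\ell(\tV)$ to $S_\ell(V)$.
\end{lemma}
\begin{proof}
The $K$-types of a discrete series arise from the minimal one by adding positive non-compact roots. So every highest weight of ${\rm SO}(V_+)$ in $\tpi$ has all its entries at least $\ell$ in absolute value. Decompose the closed $\bG(\R)$-span of $\VV_\ell$ as a direct integral. Almost every component is $\pi_\ell$, by the second criterion in (D2). The first assertion follows, since $\VV_\ell\boxtimes\mathbf 1$ has multiplicity one in $\pi_\ell$. The restriction of a cusp form is bounded, so the second follows from (D3).
\end{proof}

\subsection{Generalized Whittaker functions}
For $y\in V_+^p$, let $P(y)\in\VV_\ell$ be the projection of $(y_1\wedge\dots\wedge y_p)^{\otimes\ell}$. This polynomial is $\rO(V_+)$-equivariant and satisfies $P(yA)=(\det A)^\ell P(y)$. It is non-zero when $y$ has rank $p$. It is pluriharmonic, since $\VV_\ell$ does not occur in degree less than $p\ell$. For $y\in V(\R)^p$ with $y>0$, put
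\begin{equation}\label{eq:B}
B(y)=\frac{P(y_+)}{\det(y_+,y_+)^{\ell+(p-1)/2}}.
\end{equation}
Identify $X^p$ with $M_p$ using the basis $(e_i)$. For $T\in V_0(\R)^p$ with $T>0$, define
\begin{equation}\label{eq:W}
W_T(g)=\int_{X(\R)^p}B\big(g^{-1}(T+x)\big)\,\psi_\infty(\tr x)\,dx.
\end{equation}

\begin{lemma}\label{Wlemma}
The integral \eqref{eq:W} and its right derivatives converge absolutely and have moderate growth. The function $W_T$ is not identically zero. For $\sn\in\bN(\R)$ and $(A,\gamma)\in\GL_p(\R)\times\rO(V_0)(\R)$,
\begin{equation}\label{eq:equiv}
W_T\big(\sn\,(A,\gamma)\,g\big)=\psi_T(\sn)\,(\det A)^\ell|\det A|^{p-1}\,W_{\gamma^{-1}TA}(g).
\end{equation}
If $T'\in V'(\R)^p$ and $T+T'>0$, then $\widetilde W_{T+T'}|_{\bG(\R)}=W_T$.
\end{lemma}
\begin{proof}
We have $B(yA^{-1})=(\det A)^\ell|\det A|^{p-1}B(y)$, and the same holds for all derivatives of $B$ along $\bG(\R)$. These derivatives are smooth wherever $y_+$ has rank $p$. The positive $y$ with $(y_+,y_+)=1$ form a bounded set. Hence each derivative is $O(\det(y_+,y_+)^{-(\ell+p-1)/2})$ for $y>0$.

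For such $y$ we have $(y_+,y_+)\leq M(y)\leq2(y_+,y_+)$ and $M(g^{-1}y)\geq\|g\|^{-2}M(y)$. So the integrands are bounded by a constant times a power of $\|g\|$ times $\det(1+x^{\rm t}x)^{-(\ell+p-1)/2}$. This is integrable since $\ell>p$.

The element $\exp(-\sum e_i\wedge y_i)$ sends $T+x$ to $T+x-((y_i,T_j))_{ij}$. Moreover,
\[(A,\gamma)^{-1}(T+x)=(\gamma^{-1}TA+A^{-1}xA)A^{-1}.\]
These two identities give \eqref{eq:equiv}. If $W_T=0$, then $W_{TA}(1)=0$ for all invertible $A$. This says that the Fourier transform of $x\mapsto B(T+x)$ vanishes, contradicting $B(T)\neq0$. The last assertion holds because $B(y)$ depends only on $y_+$.
\end{proof}

In the rest of this section we work on $\tG$. Let $\mathcal D_1$ be the holomorphic discrete series of $\bH_1(\R)$ of scalar weight $k$. It is integrable, as $k>2p$. Let $E_1$ be the projector of its lowest weight vector. Put
\[\Phi_1(y)=\ip{P(y_+)}{w}\,e^{-\pi\tr M(y)}\in\cS(\tV(\R)^p).\]
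By \cite{KV}, $\Phi_1$ transforms under ${\rm U}(p)$ by $\det^{\ell-\kappa}=\det^k$.

\begin{lemma}\label{E1}
The function $E_1\Phi_1$ is supported on $\{y>0\}$, where it is a non-zero constant multiple of
\[\det(y,y)^{k-(p+1)/2}e^{-\pi\tr(y,y)}\ip{B(y)}{w}.\]
The theta lift of $\mathcal D_1$ is $\tpi$, and $E_1\Phi_1$ is the image of $w$ under an embedding of $\tpi$ in $L^2(\tV(\R)^p)$.
\end{lemma}
\begin{proof}
The integral defining $E_1\Phi_1$ reduces to one over the elements $\sn(t)\sm(A)$ with $\det A>0$, for the measure $(\det A)^{-p-1}dt\,d^\times A$. There the conjugate matrix coefficient is $(\det A)^k\det((1+AA^{\rm t}+it)/2)^{-k}$.

By Siegel's integral formula, the integral over $t$ vanishes unless $y>0$. For $y>0$ it is a non-zero constant times $(\det A)^k\det(y,y)^{k-(p+1)/2}e^{-\pi\tr(y,y)(1+AA^{\rm t})}$. As $k+D/2=\ell+2p$, the remaining integral is
\[\ip{P(y_+)}{w}\int(\det A)^{2\ell+p-1}e^{-2\pi\tr(y_+A,y_+A)}\,d^\times A,\]
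which is a non-zero multiple of $\ip{B(y)}{w}$.

By (W1), the $\mathcal D_1$-isotypic part of $L^2$ is $\mathcal D_1\otimes\pi'$, where $\pi'$ is irreducible, unitary, and has the infinitesimal character of $\tpi$. The formula shows that $\pi'$ contains $\VV_\ell\boxtimes\mathbf 1$. So $\pi'=\tpi$ by (D2).
\end{proof}

\begin{prop}\label{unique}
Let $T\in\tV_0(\R)^p$ have non-degenerate Gram matrix. The space of continuous $(\tN(\R),\psi_T)$-equivariant functionals on $\tpi^\infty$ is zero unless $T>0$. If $T>0$, it is spanned by a functional $\cW_T$ with $\cW_T(\tpi(g)w')=\ip{\widetilde W_T(g)}{w'}$ for all real $w'\in\VV_\ell$.
\end{prop}
\begin{proof}
By Lemma~\ref{E1}, for each $y>0$ the map $w'\mapsto\ip{B(g^{-1}y)}{w'}$ extends to a $(\mathfrak g,K)$-map from $\tpi$ to functions of $g$. By Lemma~\ref{Wlemma} the same is true for $\widetilde W_T$, and the image has moderate growth. The Casselman--Wallach theorem then gives $\cW_T\neq0$.

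Now $\psi_T$ is the character attached to a nilpotent orbit of type $(3^p,1^{D-3p})$. This orbit is the theta lift of the orbit of type $(2^p)$ in $\mathfrak{sp}_{2p}$ determined by $(T,T)$. By \cite[Theorem 1.1]{GZ}, the $\psi_T$-functionals on the full theta lift of $\mathcal D_1$ correspond bijectively to the functionals on $\mathcal D_1^\vee$ which are equivariant for the corresponding character of the Siegel unipotent radical. The latter space is a line for definite forms of one sign, and is zero otherwise. Since $\tpi$ is a quotient of the full lift, this bounds the dimension. The existence of $\cW_T$ for $T>0$ determines the sign.
\end{proof}

\subsection{Fourier expansion}
\begin{prop}\label{FE}
Theorem~\ref{main}(1) holds for the forms in $S_\ell(\tV)$.
\end{prop}
\begin{proof}
Let $\varphi\in S_\ell(\tV)$, and let $f_T$ be the $\psi_T$-coefficient of $\iota_\varphi(w)(g_f\,\cdot)$, a bounded function on $\tG(\R)$. By Proposition~\ref{unique}, it suffices to show that $f_T=0$ unless $T>0$. Since $E\iota_\varphi(w)=\iota_\varphi(w)$, we have
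\[f_T(g)=d_{\tpi}\int_{\tN(\R)\backslash\tG(\R)}\overline{c_T(g,g')}f_T(g')\,dg',\]
where
\[c_T(g,g')=\int_{\tN(\R)}\ip{\tpi(g^{-1}\sn g')w}{w}\,\overline{\psi_T(\sn)}\,d\sn.\]
By Lemma~\ref{L1}, $c_T(g,\cdot)$ is a bounded $\psi_T$-Whittaker function of $\tpi$. So it vanishes when $T$ is non-degenerate and not positive. Such $T$ are dense in the complement of $\{T>0\}$, because $\tV_0$ is indefinite. As $c_T$ is continuous in $T$, it vanishes on the whole complement.
\end{proof}

\section{Theta lifts of coherent cohomology classes}\label{s4}

\subsection{The archimedean correspondence}
Let $\sigma$ be the discrete series of $\bH(\R)$ with Harish-Chandra parameter
\[(k-1,\dots,k-p,\ m-\tilde q/2,\dots,1-\tilde q/2).\]
Its minimal $K$-type has highest weight $\mu=(k,\dots,k,-\kappa,\dots,-\kappa)$, with $p$ entries equal to $k$. It is integrable by (D1), because $\tilde q/2-m>n$ and $\ell-\tilde q+1>2n-1$. Let $v_0\in\sigma$ be a highest weight vector of this $K$-type.

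Let $\mathcal D_2$ be the antiholomorphic discrete series of $\bH_2(\R)$ with minimal $K$-type $\det^{-\kappa}$. It is integrable, as $\kappa>2m$. Let $E_2$ be the projector of that $K$-type.

\begin{prop}\label{arch}
The $\tpi$-isotypic part of $L^2(\tV(\R)^n)$ is $\sigma\otimes\tpi$, and $E_1E_2v_0\neq0$.
\end{prop}
\begin{proof}
Let $\Phi_2=e^{-\pi\tr M}$ on $\tV(\R)^m$, and put $\Phi_0=\Phi_1\otimes\Phi_2$. By \cite{KV}, $\Phi_0$ is a highest weight vector of weight $\mu$ for ${\rm U}(n)$. The projectors $E,E_1,E_2$ commute, so Lemma~\ref{E1} gives
\[\|EE_1E_2\Phi_0\|^2=d_{\tpi}\|E_1\Phi_1\|^2\int_{\tG(\R)}|\ip{\tpi(g)w}{w}|^2\,\ip{\omega(g)E_2\Phi_2}{\Phi_2}\,dg.\]
The last factor is a positive multiple of $\int_{\bH_2(\R)}\overline{c_2(h)}\ip{\omega(h,g)\Phi_2}{\Phi_2}\,dh$, where $c_2$ is the matrix coefficient of $\mathcal D_2$. This integrand is bi-invariant under ${\rm U}(m)$. It is positive at $h=\sm(A)$ with $A$ positive diagonal, since $c_2(\sm(A))>0$ and $\Phi_2$ is a positive function. By the Cartan decomposition it is positive everywhere. Therefore $EE_1E_2\Phi_0\neq0$.

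By (W1) the $\tpi$-isotypic part is $\sigma'\otimes\tpi$, where $\sigma'$ is irreducible and has the infinitesimal character of $\sigma$. Since $E\Phi_0\neq0$, the representation $\sigma'$ contains the $K$-type $\mu$. So $\sigma'=\sigma$ by (D2), and $E\Phi_0$ is a multiple of $v_0\otimes w$.
\end{proof}

For $\Phi\in\cS(\tV(\R)^n)$ and $v\in\sigma^\infty$, project $\Phi$ to $\sigma\otimes\tpi$ and take the inner product with $v$. Call the result $\mathbf t(\Phi,v)\in\tpi^\infty$. Let $\cA(\sigma)$ be the $\bH(\A_f)$-module of $\bH(\R)$-maps from $\sigma^\infty$ to the smooth cusp forms on $\bH$.

\begin{prop}\label{lift}
For $F\in\cA(\sigma)$ and $\Phi_f\in\cS(\tV(\A_f)^n)$ there is a unique form $\varphi=\theta(F,\Phi_f)\in S_\ell(\tV)$ such that, for all $\Phi$ and $v$,
\begin{equation}\label{eq:lift}
\int_{[\bH]}\theta(h,g;\Phi\otimes\Phi_f)\overline{F(v)(h)}\,dh=\iota_\varphi(\mathbf t(\Phi,v))(g).
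\end{equation}
\end{prop}
\begin{proof}
By (W2) with $j=2n$, the left side lies in $L^2([\tG])$ and is continuous in $(\Phi,v)$. For $K$-finite data these functions span a unitarizable quotient of the full theta lift of $\sigma$. Such a quotient is semisimple, so it is $0$ or $\tpi$ by (W1). Thus the map factors through $\mathbf t$. Its image is cuspidal by (D3).
\end{proof}

\subsection{The rational structure}
Let $\Psi_0$ be the Gaussian on $U(\R)^m$. As $U$ is negative definite, $\overline{\theta_U(\cdot\,;\Psi_0\otimes\Psi_f)}$ is a holomorphic Siegel form of weight $\kappa$ on $\bH_2$. Its Fourier coefficients lie in $\Qab$ if $\Psi_f$ is $\Qab$-valued. For $F\in\cA(\sigma)$ put
\[f_{F,\Psi_f}(h_1)=\int_{[\bH_2]}F(v_0)(h_1h_2)\,\overline{\theta_U(h_2;\Psi_0\otimes\Psi_f)}\,dh_2,\qquad h_1\in\bH_1(\A).\]

\begin{prop}\label{coh}
The function $f_{F,\Psi_f}$ is a holomorphic Siegel cusp form of weight $k$. There is an $\bH(\A_f)$-stable $\Qab$-subspace $\cA(\sigma)^{\rm rat}$, spanning $\cA(\sigma)^{\rm sc}$ over $\C$, such that $f_{F,\Psi_f}$ has Fourier coefficients in $\Qab$ whenever $F\in\cA(\sigma)^{\rm rat}$ and $\Psi_f$ is $\Qab$-valued.
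\end{prop}
\begin{proof}
Let $A_n$ be the tower of connected Siegel modular varieties of degree $n$. The tower, its $\bH(\A_f)$-action, its automorphic vector bundles and its smooth toroidal compactifications are defined over $\Qab$, and the $q$-expansion principle holds \cite{FC}.

Let $\mathcal E_\nu$ be the bundle whose sections are the Siegel forms of weight $\nu$, and $V_\nu$ the corresponding representation of ${\rm U}(n)$. We use the following results of Harris \cite[\S2]{Ha1}, \cite{Ha2}. The cohomology of the subcanonical extension $\mathcal E_\nu^{\rm sub}$ does not depend on the compactification. It is computed by the Dolbeault complex of rapidly decreasing forms,
\[{\rm Hom}_{{\rm U}(n)}\big(\wedge^\bullet\mathfrak p^-\otimes V_\nu,\ C^\infty_{\rm rd}([\bH])\big).\]
Pull-back and Serre duality are given by restriction and by integration of forms, the latter up to a fixed constant.

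Take $\nu=(k,\dots,k,m+1-\kappa,\dots,m+1-\kappa)$, with $p$ entries equal to $k$. Let $d=m(m+1)/2=\dim A_m$, and let $\mathcal H$ be the limit of $H^d(\mathcal E_\nu^{\rm sub})$ over all levels. Let $\eta$ generate $\wedge^d\mathfrak p_2^-$, where $\mathfrak p_2^-$ is the part of $\mathfrak p^-$ belonging to $\bH_2$. Let $u_\nu$ be a highest weight vector of $V_\nu$. Then $\eta\otimes u_\nu$ is a highest weight vector of weight $\mu$. For a cocycle $x$ put $x^\flat=x(\eta\otimes u_\nu)$.

Write $\mathcal L$ for the Hodge line bundle. On $A_p\times A_m$, the line $\C u_\nu$ defines a direct summand $\mathcal L^k\boxtimes\mathcal L^{m+1-\kappa}$ of $\mathcal E_\nu$. Pull back to compatible compactifications, project to this summand, and take the K\"unneth component of bidegree $(0,d)$. This gives a map defined over $\Qab$,
\[\mathcal H\longrightarrow H^0\big((\mathcal L^k)^{\rm sub}\big)\otimes H^d\big((\mathcal L^{m+1-\kappa})^{\rm sub}\big).\]
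The canonical bundle of a compactification of $A_m$ is $(\mathcal L^{m+1})^{\rm sub}$. So the last factor is paired by Serre duality with the holomorphic forms $\vartheta$ of weight $\kappa$. It follows that
\[h_1\longmapsto\int_{[\bH_2]}x^\flat(h_1h_2)\vartheta(h_2)\,dh_2\]
is a holomorphic cusp form of weight $k$. If the class of $x$ and the coefficients of $\vartheta$ are defined over $\Qab$, then the coefficients of this form lie in $C_0\Qab$, for a constant $C_0\neq0$ independent of $x$, $\vartheta$ and the level.

The infinitesimal character of $\sigma$ is $(\nu_i-i)_i$. For $F\in\cA(\sigma)$, compose a projection $\wedge^d\mathfrak p^-\otimes V_\nu\to V_\mu\subset\sigma$ with $F$. The result is harmonic, by the Okamoto--Ozeki formula for the Laplacian \cite[\S4]{Ha1}. This gives a cocycle $x$ with $x^\flat=F(v_0)$, which proves the first assertion.

The subspace $\mathcal H^{\rm sc}$ is stable under ${\rm Aut}(\C/\Qab)$, so it is defined over $\Qab$. It is computed by $C^\infty_{\rm rd}([\bH])^{\rm sc}$, which is the space of smooth vectors in the supercuspidal part of $L^2_{\rm cusp}$. By Hodge theory, each class in $\mathcal H^{\rm sc}$ has a unique harmonic representative $x$. The values of $x$ lie in a finite sum of cuspidal representations, which have the infinitesimal character of $\sigma$ by the Casselman--Osborne lemma.

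Since $x^\flat$ is zero or a highest weight vector of weight $\mu$, (D2) shows that $x^\flat=F_x(v_0)$ for a unique $F_x\in\cA(\sigma)^{\rm sc}$. The map $x\mapsto F_x$ is $\bH(\A_f)$-equivariant, and it is surjective by the construction above. We define $\cA(\sigma)^{\rm rat}$ to be the set of $C_0^{-1}F_x$ with $x\in\mathcal H^{\rm sc}$ defined over $\Qab$.
\end{proof}

\subsection{A non-vanishing result}
\begin{prop}\label{nonzero}
There are $F\in\cA(\sigma)$ and $\Psi_f$ with $f_{F,\Psi_f}\neq0$.
\end{prop}
\begin{proof}
By Lemma~\ref{sc} with $W=0$, there are $\Psi_5\in\cS(U(\Q_5)^m)^{\rm sc}$ and $u\in U^m$ with $\Psi_5(u)\neq0$. Since $U$ is definite, we can choose the other components of $\Psi_f$ so that $u$ is the only rational point of the support with Gram matrix $(u,u)$. Then $\theta_U(\cdot\,;\Psi_0\otimes\Psi_f)$ is a non-zero cusp form.

Let $\xi$ be its product with a non-zero holomorphic cusp form of weight $k$ on $\bH_1$. This is a bounded function on $[\bH']$, where $\bH'=\bH_1\times\bH_2$. After a finite adelic translation we may assume that $\xi(1)\neq0$. It suffices to find $F$ with $\int_{[\bH']}F(v_0)\bar\xi\neq0$.

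Let $\Gamma_j\subset\Sp_{2n}(\mathbb Z)$ be the principal congruence subgroup of level $j!$. By Lemma~\ref{L1}, (D3) and strong approximation, the series $F_j(v)(h)=\sum_{\gamma\in\Gamma_j}\ip{\sigma(\gamma h)v}{v_0}$ defines an element of $\cA(\sigma)$. For large $j$, the integral $\int_{[\bH']}F_j(v_0)\bar\xi$ is a positive multiple of
\[\sum_{\gamma\in\Gamma_j/(\Gamma_j\cap\bH')}\int_{\bH'(\R)}\ip{\sigma(\gamma h)v_0}{v_0}\,\overline{\xi(h)}\,dh.\]
This converges absolutely by Lemma~\ref{L1}. The index sets decrease to the identity coset as $j\to\infty$, so the sum tends to its term $\gamma=1$.

In that term we may average $\xi$ on the left over ${\rm U}(p)\times{\rm U}(m)$ against its $K$-type. By the mean value property, this replaces $\xi$ by $\xi(1)$ times the matrix coefficient of $\mathcal D_1\otimes\mathcal D_2$. So the term is a positive multiple of $\overline{\xi(1)}\,\|E_1E_2v_0\|^2$, which is non-zero by Proposition~\ref{arch}.
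\end{proof}

\section{Fourier coefficients of the theta lifts}\label{s5}

The goal of this section is the following result.

\begin{thm}\label{rat}
There is a constant $C\neq0$ such that $a_T(\theta(F,\Phi_f),g_f)\in C\cdot\Qab$ for all $F\in\cA(\sigma)^{\rm rat}$, all $\Qab$-valued $\Phi_f$, all $T>0$ and all $g_f\in\tG(\A_f)$.
\end{thm}

For a positive definite symmetric $p\times p$ matrix $S$, define $T_S\in\tV_0^p$ by
\[(T_S)_i=f_{p+i}+\sum_jS_{ij}e_{p+j}.\]
Its Gram matrix is $2S$. By Witt's theorem, every rational $T>0$ equals $\gamma T_S$ for some rational $S$ and some $\gamma\in\rO(\tV_0)(\Q)$. Then \eqref{eq:equiv} gives $a_T(\varphi,g_f)=a_{T_S}(\varphi,\gamma^{-1}g_f)$. A finite adelic translation can be absorbed in $\Phi_f$. So it suffices to consider $a_{T_S}(\theta(F,\Phi_f),1)$.

\subsection{Unfolding}
The following formulas hold over $\R$, $\A_f$ and $\A$. Write $x\in\tV^n$ as $\sum_{i\leq2p}(e_ia_i+f_ib_i)+u$, where $a_i,b_i$ are rows of length $n$ and $u\in U^n$. Put
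\[\widehat\Phi(z,u)=\int\Phi(x)\,\psi\Big(\sum_ic_i\cdot a_i\Big)\,da,\]
where $z$ is the $2p\times2n$ matrix with rows $z_i=(b_i,c_i)$. Let $[z_i,z_j]=c_i\cdot b_j-c_j\cdot b_i$. In this mixed model, $h\in\bH$ acts by
\begin{equation}\label{eq:mixed}
\widehat{\omega(h)\Phi}(z,\cdot)=\omega_U(h)\widehat\Phi(zh,\cdot).
\end{equation}
For $i\leq p$, a substitution in the integral gives the action of $\tN$:
\begin{enumerate}
\item[(a)] $\exp(t\,e_i\wedge e_j)$, for $j\leq2p$, multiplies $\widehat\Phi$ by $\psi(t[z_i,z_j])$;
\item[(b)] $\exp(e_i\wedge y)$, for $y\in U$, multiplies $\widehat\Phi$ by $\psi(c_i\cdot(y,u))$ at the points where $b_i=0$;
\item[(c)] $\exp(t\,e_i\wedge f_{p+j})$, for $1\leq j\leq p$, substitutes $z_{p+j}+tz_i$ for $z_{p+j}$.
\end{enumerate}
The elements (a) and (b) generate a normal subgroup of $\tN$, and the elements (c) form a complement isomorphic to $M_p$.

Let $\mathcal X$ be the closed subvariety defined by $[z_i,z_j]=0$ and $[z_i,z_{p+j}]=\delta_{ij}$ for $i,j\leq p$. Let $\epsilon_i$ be the standard rows. For $A\in M_p$, let $z(A)\in\mathcal X$ have rows
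\[z_i=(0,\epsilon_i),\qquad z_{p+i}=\Big(\epsilon_i,\sum_{j\leq p}A_{ij}\epsilon_j\Big)\qquad(i\leq p).\]
By Witt's theorem for symplectic spaces, we have an isomorphism
\begin{equation}\label{eq:X}
(\bH_2\backslash\bH)\times\{A:A^{\rm t}=-A\}\xrightarrow{\ \sim\ }\mathcal X,\qquad(h,A)\mapsto z(A)h.
\end{equation}
Let $\bR=\{\sn(t):t\in{\rm Sym}_p\}\times\bH_2\subset\bH_1\times\bH_2$, and note that $z(A)\sn(t)=z(A+t)$. Define $r_S(\Phi)\in\cS(U^m)$ by
\[r_S(\Phi)(u')=\int_{M_p}\widehat\Phi\big(z(A),(0,u')\big)\,\psi(-\tr SA)\,dA.\]
It satisfies
\begin{equation}\label{eq:rS}
r_S\big(\omega(\sn(t)h_2)\Phi\big)=\psi(\tr St)\,\omega_U(h_2)\,r_S(\Phi).
\end{equation}

\begin{lemma}\label{unfold}
For rational $S$ and $\Phi\in\cS(\tV(\A)^n)$,
\[\int_{[\tN]}\theta(h,\sn;\Phi)\,\overline{\psi_{T_S}(\sn)}\,d\sn=\sum_{\gamma\in\bR(\Q)\backslash\bH(\Q)}\theta_U\big(1;r_S(\omega(\gamma h)\Phi)\big).\]
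The sum of the absolute values of the terms has moderate growth in $h$.
\end{lemma}
\begin{proof}
By Poisson summation, $\theta(h,1;\Phi)=\sum_{z,u}\widehat{\omega(h)\Phi}(z,u)$. Integration over the elements (a) restricts the sum to $z\in\mathcal X(\Q)$. By \eqref{eq:X}, such a point is uniquely $z(A)\gamma$, with $A\in M_p(\Q)$ and $\gamma$ in a set of representatives of $\bR(\Q)\backslash\bH(\Q)$.

By \eqref{eq:mixed} and the automorphy of the theta series of $U$, the terms with this $z$ add up to $\sum_u\widehat{\omega(\gamma h)\Phi}(z(A),u)$. Integration over (b) leaves only $u=(0,u')$. The integral over (c) and the sum over $A$ then combine to give $r_S$. Finally, the sum of absolute values is at most the integral of $\sum_{z,u}|\widehat{\omega(h,\sn)\Phi}(z,u)|$ over a compact set of $\sn$.
\end{proof}

We record how much freedom there is in the function $h\mapsto r_S(\omega(h)\Phi)$. If $\widehat\Phi=\Phi'\otimes\Phi''$, then
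\begin{equation}\label{eq:alpha}
\begin{gathered}
r_S(\omega(h)\Phi)=\alpha(h)\cdot(\omega_U(h)\Phi'')(0,\cdot),\\
\alpha(h)=\int_{M_p}\Phi'(z(A)h)\,\psi(-\tr SA)\,dA.
\end{gathered}
\end{equation}
Since $\mathcal X$ is closed, \eqref{eq:X} shows that $\alpha$ can be any smooth function, compactly supported modulo $\bR$, with $\alpha(\sn(t)h_2h)=\psi(\tr St)\alpha(h)$. For the same reason, for arbitrary $\Phi$, the function $r_S(\omega(h)\Phi)$ is compactly supported modulo $\bR$ over $\A_f$, and rapidly decreasing modulo $\bR$ over $\R$.

\subsection{Non-archimedean components}
Let $\Lambda_S$ be the space of continuous sesquilinear forms on $\cS(U(\R)^m)\times\sigma^\infty$ which are invariant under $\bR(\R)$, acting on the first factor as in \eqref{eq:rS}. For $\lambda\in\Lambda_S$ put
\[I_S(\lambda)(\Phi,v)=\int_{\bR(\R)\backslash\bH(\R)}\lambda\big(r_S(\omega(h)\Phi),\sigma(h)v\big)\,dh.\]
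The map $I_S$ is injective. Indeed, if $I_S(\lambda)=0$, then varying $\alpha$ in \eqref{eq:alpha} gives $\lambda(\Phi''(0,\cdot),v)=0$ for all $\Phi''$ and $v$.

Each pair $(F,\Psi_f)$ defines an element of $\Lambda_S$ by
\[\lambda_{S,F,\Psi_f}(\Psi,v)=\int_{[\bR]}\psi(\tr St)\,\theta_U(h_2;\Psi\otimes\Psi_f)\,\overline{F(v)(\sn(t)h_2)}\,dt\,dh_2.\]
We also put
\begin{equation}\label{eq:finite}
\lambda(S,F,\Phi_f)=\int_{\bR(\A_f)\backslash\bH(\A_f)}\lambda_{S,\,h_fF,\,r_S(\omega(h_f)\Phi_f)}\,dh_f.
\end{equation}

\begin{lemma}\label{finite}
For $\varphi=\theta(F,\Phi_f)$ we have
\begin{equation}\label{eq:key}
a_{T_S}(\varphi,1)\cdot\cW_{T_S}\circ\mathbf t=I_S\big(\lambda(S,F,\Phi_f)\big).
\end{equation}
If $F\in\cA(\sigma)^{\rm rat}$ and $\Phi_f$ is $\Qab$-valued, then $\lambda(S,F,\Phi_f)$ is a finite sum of forms $\lambda_{S,F',\Psi_f}$ with $F'\in\cA(\sigma)^{\rm rat}$ and $\Psi_f$ $\Qab$-valued. Moreover, for any $F$ and $\Psi_f$ there is a $\Phi_f$ with $\lambda(S,F,\Phi_f)=\lambda_{S,F,\Psi_f}$.
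\end{lemma}
\begin{proof}
For \eqref{eq:key}, take the $\psi_{T_S}$-coefficient of \eqref{eq:lift} at $g=1$, insert Lemma~\ref{unfold}, and unfold. The integrand of \eqref{eq:finite} is locally constant with compact support, and $r_S(\omega(h_f)\Phi_f)$ is $\Qab$-valued if $\Phi_f$ is. This gives the second assertion. For the last one, use \eqref{eq:alpha} with $\Phi''(0,\cdot)=\Psi_f$ and with $\alpha$ supported near the identity coset.
\end{proof}

\subsection{Archimedean components}
We do not evaluate the integral $I_S$. We first move it to $S=1$, and then compare it with a single non-zero example.

Let $\beta=S^{1/2}$. Write $\doteq$ for equality up to an integral power of $\det\beta$, and note that $\det\beta\in\Qab$. Let $h_\beta=\sm(\beta)\in\bH_1(\R)$. For $\lambda\in\Lambda_S$, define $\lambda^\natural\in\Lambda_1$ by $\lambda^\natural(\Psi,v)=\lambda(\Psi,\sigma(h_\beta^{-1})v)$.

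\begin{lemma}\label{transport}
For $\varphi=\theta(F,\Phi_f)$ we have
\begin{equation}\label{eq:A}
I_1\big(\lambda(S,F,\Phi_f)^\natural\big)\doteq a_{T_S}(\varphi,1)\cdot\cW_{T_1}\circ\mathbf t.
\end{equation}
If $c(S)$ is the $S$th Fourier coefficient of the holomorphic form $f_{F,\Psi_f}$, then
\begin{equation}\label{eq:Bev}
\lambda^\natural_{S,F,\Psi_f}(\Psi_0,v_0)\doteq e^{-2\pi p}\,\overline{c(S)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $g_\beta\in\tG(\R)$ act by $\beta$ on $\langle e_1,\dots,e_p\rangle$, by $\beta^{-1}$ on $\langle e_{p+1},\dots,e_{2p}\rangle$, dually on the $f_i$, and trivially on $U$. By \eqref{eq:equiv}, $\cW_{T_S}\doteq\cW_{T_1}\circ\tpi(g_\beta)$. In the mixed model,
\[\widehat{\omega(h_\beta,g_\beta)\Phi}\big(z(A),(0,u')\big)=(\det\beta)^\kappa\,\widehat\Phi\big(z(\beta^{-1}A\beta^{-1}),(0,u')\big).\]
Hence $r_S(\Phi)\doteq r_1(\omega(h_\beta,g_\beta)\Phi)$. As $h_\beta$ normalizes $\bR(\R)$, we may substitute $h_\beta^{-1}h$ for $h$ in $I_S$. This gives
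\[I_S(\lambda)(\Phi,v)\doteq I_1(\lambda^\natural)(\omega(g_\beta)\Phi,v).\]
Now \eqref{eq:A} follows from \eqref{eq:key} and the $\tG(\R)$-equivariance of $\mathbf t$.

The left side of \eqref{eq:Bev} is the complex conjugate of
\[\int_{[{\rm Sym}_p]}f_{F,\Psi_f}(\sn(t)h_\beta^{-1})\,\psi(-\tr St)\,dt=c(S)(\det\beta)^{-k}e^{-2\pi\tr(S\beta^{-2})},\]
and $\tr(S\beta^{-2})=p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rat}]
By Proposition~\ref{nonzero}, \eqref{eq:Bev} and the last assertion of Lemma~\ref{finite}, there is a triple $(S_*,F_*,\Phi_{f,*})$ such that $\lambda_*=\lambda(S_*,F_*,\Phi_{f,*})^\natural$ satisfies $\lambda_*(\Psi_0,v_0)\neq0$. By \eqref{eq:A}, $I_1(\lambda_*)=a_*\cW_{T_1}\circ\mathbf t$ for some $a_*\in\C$. Since $I_1$ is injective, $a_*\neq0$.

Now take any triple $(S,F,\Phi_f)$. Put $\lambda=\lambda(S,F,\Phi_f)^\natural$ and $a=a_{T_S}(\theta(F,\Phi_f),1)$. By \eqref{eq:A} and injectivity again, $a_*\lambda\doteq a\lambda_*$. Evaluating at $(\Psi_0,v_0)$ gives
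\[a\doteq\frac{a_*}{\lambda_*(\Psi_0,v_0)}\,\lambda(\Psi_0,v_0).\]
If $F\in\cA(\sigma)^{\rm rat}$ and $\Phi_f$ is $\Qab$-valued, then $\lambda(\Psi_0,v_0)\in e^{-2\pi p}\Qab$, by Lemma~\ref{finite}, \eqref{eq:Bev} and Proposition~\ref{coh}. So we may take $C=e^{-2\pi p}a_*/\lambda_*(\Psi_0,v_0)$.
\end{proof}

\section{Restriction to ${\rm O}(V)$}\label{s6}

\subsection{The restricted lifts span}
\begin{thm}\label{span}
The restrictions to $\bG(\A)$ of the forms $\theta(F,\Phi_f)$, with $F\in\cA(\sigma)^{\rm sc}$, span $S_\ell(V)$.
\end{thm}

By Lemma~\ref{res}, these restrictions span a $\bG(\A_f)$-submodule of the admissible unitary module $S_\ell(V)$. So we must show that no $\varphi_0\neq0$ is orthogonal to all of them. Put $f=\iota_{\varphi_0}(w)$. After a finite adelic translation, we may assume that $f|_{\bG(\R)}\neq0$. For $\Phi\in\cS(\tV(\A)^n)$ put
\[J(\Phi)=\int_{[\bG]}\big(E\,\theta(1,\cdot\,;\Phi)\big)(g)\,\overline{f(g)}\,dg.\]

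\begin{lemma}\label{J}
We have $J(\Phi_\infty\otimes\Phi_f)\neq0$ for some $\Phi_\infty$ and some $\Phi_f\in\cS(\tV(\A_f)^n)^{\rm sc}$.
\end{lemma}
\begin{proof}
Let $c(\tilde g)=d_{\tpi}\ip{\tpi(\tilde g)w}{w}$, so that
\[J(\Phi)=\int_{[\bG]}\int_{\tG(\R)}\overline{f(g)c(\tilde g)}\sum_{x\in\tV^n}\Phi(\tilde g^{-1}g^{-1}x)\,d\tilde g\,dg.\]

\emph{Convergence.} The function $\sum_x|\Phi(\tilde g^{-1}x)|$ lies in $L^1([\tG])$ by (W2). We have $|c|\leq|\beta|*|c|$ for some $\beta\in C_c^\infty(\tG(\R))$. Right translation by $|c|$ preserves $L^1([\tG])$, and right translation by $|\beta|$ sends $L^1$-functions of fixed level to functions of moderate growth. As $f$ decreases rapidly, the expression converges absolutely.

\emph{Isolation of one orbit.} Let $x_0\in V^n$ be a basis of $V$, and let $x'\in V'^n$. Multiply $\Phi_3$ by the characteristic function of the $\bG(\Q_3)$-invariant set
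\[\{y+y':\ (y,y)\equiv(x_0,x_0),\ y'\equiv x'\bmod3^j\},\]
where $y\in V(\Q_3)^n$ and $y'\in V'(\Q_3)^n$. The group $\bG(\Q)$ acts simply transitively on the $y\in V^n$ with $(y,y)=(x_0,x_0)$. By dominated convergence, the resulting values of $J$ tend, as $j\to\infty$, to
\begin{equation}\label{eq:orbit}
\int_{\bG(\A_f)}L(x',g_f)\,\Phi_f(g_f^{-1}x_0+x')\,dg_f,
\end{equation}
where
\begin{align*}
L(x',g_f)&=\int_{\tG(\R)}\Phi_\infty\big(\tilde g^{-1}(x_0+x')\big)\,\rho(\tilde g,g_f)\,d\tilde g,\\
\rho(\tilde g,g_f)&=\int_{\bG(\R)}\overline{f(gg_f)\,c(g^{-1}\tilde g)}\,dg.
\end{align*}
The last integral converges by Lemma~\ref{L1}, and is continuous in $\tilde g$. It now suffices to make \eqref{eq:orbit} non-zero with $\Phi_5$ in the supercuspidal part.

\emph{The real place.} By Lemma~\ref{res} and Schur orthogonality, the restriction of $\rho(\cdot,1)$ to $\bG(\R)$ is a non-zero multiple of $\bar f$. Also $\rho$ is left invariant under the compact group $\rO(V')(\R)$, which is the stabilizer of $x_0$. So $\rho(\cdot,1)$ is a non-zero continuous function on the closed orbit $\tG(\R)x_0$. We can therefore choose $\Phi_\infty\in C_c^\infty$ with $L(0,1)\neq0$.

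For real $x'$ near $0$, the complement of $x_0+x'$ remains definite, so the integral defining $L(x',g_f)$ runs over a fixed compact set. Hence $L(x',g_f)$ is continuous at $x'=0$, for each $g_f$.

\emph{The finite places.} For $x'\in V'(\R)^n$ near $0$, define a linear form on $\cS(V(\Q_5)^n)$ by
\[\xi_{x'}(\phi)=\int_{\bG(\Q_5)}L(x',g)\,\phi(g^{-1}x_0)\,dg.\]
Then $\xi_0\neq0$. Lemma~\ref{sc} gives $\Phi_5\in\cS(\tV(\Q_5)^n)^{\rm sc}$ and $x'_5\in V'(\Q_5)^n$ with $\xi_0(\Phi_5(\cdot+x_5'))\neq0$. This integral involves only finitely many values of $L$. Hence $\xi_{x'}(\Phi_5(\cdot+x'))\neq0$ for every rational $x'$ which is close to $0$ over $\R$ and close to $x_5'$ over $\Q_5$. Such an $x'$ exists by weak approximation.

Away from $5$, let $\Phi_f$ be the characteristic function of a small neighbourhood of $x_0+x'$. Then \eqref{eq:orbit} is a positive multiple of $\xi_{x'}(\Phi_5(\cdot+x'))$.
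\end{proof}

\begin{proof}[Proof of Theorem~\ref{span}]
Take $\Phi=\Phi_\infty\otimes\Phi_f$ as in Lemma~\ref{J}, and a compact open subgroup $K_f\subset\tG(\A_f)$ fixing it. By (D3), $E\,L^2([\tG])^{K_f}$ is a finite-dimensional space of cusp forms. Let $\phi^*$ be the vector in this space representing the linear form $\phi\mapsto\int_{[\bG]}\phi\bar f$. Then
\[\mathcal F(h):=J(\omega(h)\Phi)=\int_{[\tG]}\theta(h,g;\Phi)\,\overline{\phi^*(g)}\,dg\]
is a non-zero automorphic form on $\bH$. It lies in the supercuspidal part at $5$, so it is cuspidal. By (W1) and Proposition~\ref{arch}, it is a finite sum $\sum_iF_i(v_i)$ with $F_i\in\cA(\sigma)^{\rm sc}$ and $v_i\in\sigma^\infty$.

Put $\phi(g)=\int_{[\bH]}\theta(h,g;\Phi)\overline{\mathcal F(h)}\,dh$. Then
\[\int_{[\bG]}(E\phi)\bar f=\ip{\phi}{\phi^*}=\ip{\mathcal F}{\mathcal F}\neq0.\]
By Proposition~\ref{lift}, $E\phi$ is a linear combination of the functions $\ip{\theta(F_i,\Phi_f)}{w}$. So, by Schur orthogonality for $K$, the restriction of some $\theta(F_i,\Phi_f)$ is not orthogonal to $\varphi_0$.
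\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $\tilde\varphi\in S_\ell(\tV)$, and let $\varphi$ be its restriction to $\bG(\A)$. The group $\bZ$ is the same for $V$ and $\tV$. If $T\in V_0^p$, $T'\in V'^p$ and $T+T'>0$, then $T>0$, because $V'$ is negative definite. So Proposition~\ref{FE} and the last assertion of Lemma~\ref{Wlemma} show that $\varphi$ has an expansion as in (1), with
\begin{equation}\label{eq:restrict}
a_T(\varphi,g_f)=\sum_{T'\in V'^p,\ T+T'>0}a_{T+T'}(\tilde\varphi,g_f).
\end{equation}
This sum is finite: the $T'$ which contribute lie in a lattice and satisfy $-(T',T')<(T,T)$. By Theorem~\ref{span}, every $\varphi\in S_\ell(V)$ is such a restriction. This proves (1).

By Theorem~\ref{span} and Proposition~\ref{coh}, $S_\ell(V)$ is spanned by the restrictions of the forms $C^{-1}\theta(F,\Phi_f)$, with $F\in\cA(\sigma)^{\rm rat}$ and $\Phi_f$ $\Qab$-valued. Their coefficients lie in $\Qab$, by Theorem~\ref{rat} and \eqref{eq:restrict}. This proves (2).

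For (3), let $Y\subset V$ be totally isotropic of dimension $2p-1$. Such a subspace exists when $q>2p$, by Meyer's theorem. Suppose that $\varphi_\bZ=0$, and expand $\varphi$ along the abelian group $\exp(Y\wedge Y)$. Its characters are indexed by the alternating forms on $Y$, and each of these forms vanishes on some subspace $X'\subset Y$ of dimension $p$. The corresponding term is then a Fourier coefficient of the constant term of $\varphi$ along $\exp(X'\wedge X')$.

By Witt's theorem $X'=\gamma X$ for some $\gamma\in\bG(\Q)$, so this constant term is $\varphi_\bZ(\gamma^{-1}\,\cdot)=0$. Hence $\varphi=0$. Finally, $\Qab$-valued systems of coefficients which are linearly independent over $\Qab$ remain so over $\C$. Together with (2), this gives $S_\ell(V;\Qab)\otimes_{\Qab}\C=S_\ell(V)$.\qed

\begin{thebibliography}{HMY}
\bibitem[C]{C} H. Carayol, \emph{Cohomologie automorphe et compactifications partielles de certaines vari\'et\'es de Griffiths--Schmid}, Compos. Math. 141 (2005).
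\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[GZ]{GZ} R. Gomez and C.-B. Zhu, \emph{Local theta lifting of generalized Whittaker models associated to nilpotent orbits}, Geom. Funct. Anal. 24 (2014).
\bibitem[GW]{GW} B. Gross and N. Wallach, \emph{On quaternionic discrete series representations, and their continuations}, J. Reine Angew. Math. 481 (1996).
\bibitem[Ha1]{Ha1} M. Harris, \emph{Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes}, J. Differential Geom. 32 (1990).
\bibitem[Ha2]{Ha2} M. Harris, \emph{Automorphic forms and the cohomology of vector bundles on Shimura varieties}, in: Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.
\bibitem[HK]{HK} M. Harris and S. Kudla, \emph{Arithmetic automorphic forms for the nonholomorphic discrete series of ${\rm GSp}(2)$}, Duke Math. J. 66 (1992).
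\bibitem[HL]{HL} M. Harris and J.-S. Li, \emph{A Lefschetz property for subvarieties of Shimura varieties}, J. Algebraic Geom. 7 (1998).
\bibitem[HS]{HS} H. Hecht and W. Schmid, \emph{On integrable representations of a semisimple Lie group}, Math. Ann. 220 (1976).
\bibitem[HMY]{HMY} A. Hilado, F. McGlade and P. Yan, \emph{Fourier coefficients and algebraic cusp forms on ${\rm U}(2,n)$}, arXiv:2404.17743.
\bibitem[Ho]{Ho} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).
\bibitem[KV]{KV} M. Kashiwara and M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).
\bibitem[KP]{KP} M. Kerr and G. Pearlstein, \emph{Boundary components of Mumford--Tate domains}, Duke Math. J. 165 (2016).
\bibitem[KS]{KS} H. H. Kim and Y. Shan, \emph{Rationality of quaternionic Eisenstein series on ${\rm U}(2,n)$}, arXiv:2601.21223.
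\bibitem[Li]{Li} J.-S. Li, \emph{Theta lifting for unitary representations with non-zero cohomology}, Duke Math. J. 61 (1990).
\bibitem[O]{O} T. Oda, \emph{On modular forms associated with indefinite quadratic forms of signature $(2,n-2)$}, Math. Ann. 231 (1977).
\bibitem[Po1]{Po1} A. Pollack, \emph{The Fourier expansion of modular forms on quaternionic exceptional groups}, Duke Math. J. 169 (2020).
\bibitem[Po2]{Po2} A. Pollack, \emph{A quaternionic Saito--Kurokawa lift and cusp forms on $G_2$}, Algebra Number Theory 15 (2021).
\bibitem[Po3]{Po3} A. Pollack, \emph{Exceptional theta functions and arithmeticity of modular forms on $G_2$}, preprint.
\bibitem[Po4]{Po4} A. Pollack, \emph{Automatic convergence and arithmeticity of modular forms on exceptional groups}, arXiv:2408.09519.
\bibitem[Pr]{Pr} T. Przebinda, \emph{The duality correspondence of infinitesimal characters}, Colloq. Math. 70 (1996).
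\bibitem[Sc]{Sc} W. Schmid, \emph{Some properties of square-integrable representations of semisimple Lie groups}, Ann. of Math. 102 (1975).
\bibitem[TW]{TW} Y. L. Tong and S. P. Wang, \emph{Geometric realization of discrete series for semisimple symmetric spaces}, Invent. Math. 96 (1989).
\bibitem[Wa]{Wa} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in: Operator algebras and group representations II, Pitman, 1984.
\bibitem[We]{We} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965).
\end{thebibliography}
\end{document}
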